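\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{propdef}[theo]{Proposition-definition}
\newtheorem*{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Bm{{\mathbb B}^m}
\def\G{\Gamma}
\def\SU{{\rm SU}}
\def\eu{{\rm eu}}
\def\Homeo{{\rm Homeo}_+(S^1)}
\def\wt{\widetilde}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[The Euler class on smooth minimal varieties]{The Euler class on smooth minimal varieties\\ and complex hyperbolic lattices acting on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Milnor-Wood type inequalities for all the powers of the Euler class of an action on the circle, by homeomorphisms, of the fundamental group of a compact K\"ahler manifold with nef canonical bundle. In large dimension, the bound on the top power is much stronger than what holds for Toledo classes. We deduce a rigidity theorem: for Kottwitz's congruence lattices in $\SU(m,1)$, with $m+1$ a large prime, every orientation preserving action on the circle has a finite orbit.
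\end{abstract}

\maketitle

\section{Introduction}

The Milnor-Wood inequality bounds the Euler number of a flat circle bundle over a closed surface. Milnor's version concerns linear holonomies. Wood's version~\cite{Wo} allows any representation in the group $\Homeo$ of orientation preserving homeomorphisms of the circle.

The linear version has a well developed counterpart in higher dimension. A representation $\rho$ of $\pi_1(X)$ in a Lie group $G$ of Hermitian type defines a line bundle $\mathcal L_\rho$ on $X$. For $X$ a smooth variety of general type of dimension $m\geq2$, and for most classical groups of rank at most two, Koziarz and Maubon~\cite{KM1} proved an inequality which, when $K_X$ is nef, reads
$$
|\mathcal L_\rho\cdot K_X^{m-1}|\leq {\rm rk}\,G\ \frac{K_X^m}{m+1}.
$$
Costantini and Greb~\cite{CG} extended it to klt varieties, and the equality case for uniform lattices in $\SU(m,1)$ was treated in~\cite{KM2} for classical groups of any rank. The purpose of these inequalities is to recover, for complex hyperbolic lattices and other K\"ahler groups, a part of the superrigidity of higher rank lattices. What they give directly is the rigidity of \emph{maximal} representations. In this paper we study Wood's version, and we obtain for certain lattices a rigidity theorem which concerns \emph{all} representations in $\Homeo$.

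In higher rank, Ghys~\cite{Gh1} proved that every action on the circle of a lattice in a simple Lie group has a finite orbit; see also Burger and Monod~\cite{BM}. Deroin and Hurtado~\cite{DH} showed that the image is in fact finite. Complex hyperbolic lattices do not have property (T), so that even the theorem of Navas~\cite{Na} on actions of class $C^r$, $r>3/2$, does not apply to them. Moreover many of them act without finite orbit, because they surject onto $\Z$ or onto a surface group. The best candidates for rigidity are the lattices defined by division algebras, see Klingler~\cite{Kl} for their linear representations of small dimension. We call \emph{Kottwitz lattice} a congruence lattice of $\SU(m,1)$ defined by a division algebra of prime degree $m+1$ over an imaginary quadratic field (Section~\ref{arith}). Such lattices are uniform, and they exist for every imaginary quadratic field and every odd prime $m+1$.

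\begin{thmA}
Let $\G$ be a Kottwitz lattice in $\SU(m,1)$ with $m\geq 25000$. Then every representation $\rho:\G\to\Homeo$ has a finite orbit. If $\rho(\G)$ consists of $C^1$ diffeomorphisms, it is a finite group.
\end{thmA}

The bound on $m$ depends neither on the field, nor on the algebra, nor on the level. We know of no torsion free complex hyperbolic lattice for which the first conclusion has appeared in the literature. The main ingredient is the following higher dimensional form of Wood's inequality. We denote by $\eu(\rho)\in H^2(X,\R)$ the Euler class of the flat circle bundle with holonomy $\rho$; it is the image of an integral class.

\begin{thmB}
Let $X$ be a compact K\"ahler manifold of dimension $m$ with $K_X$ nef, and let $\rho:\pi_1(X)\to\Homeo$ be a representation. Then
$$
|\eu(\rho)\cdot K_X^{m-1}|\leq \frac{4}{m}\,K_X^m,
$$
and for $1\leq k\leq m$,
$$
|\eu(\rho)^k\cdot K_X^{m-k}|\leq\frac{1}{k!\,(k+1)!}\left(\frac{10\,k\log(6k)}{m}\right)^{k}K_X^m .
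$$
\end{thmB}

The first inequality is optimal up to the factor $4$: on a product of curves, the Fuchsian action of one factor gives $K_X^m/m$. The one we need is the second, for $k=m$. On a ball quotient the Toledo class of the tautological representation is $K_X/(m+1)$. Hence an argument valid for all bounded classes, such as Gromov's smoothing~\cite{Gr}, cannot bound $|\eu(\rho)^m/K_X^m|^{1/m}$ by less than a multiple of $1/m$. Theorem~B gives a multiple of $(\log m)/m^2$. On the other hand, we shall see that a Kottwitz lattice has a finite index subgroup for which every integral class of degree two is an integral multiple of $K_X/24(m+1)$. For large $m$ there is thus no room for a nonzero Euler class.

The results have some limitations. The constants are not optimal. Theorem~B is proved on smooth minimal models, not on singular canonical models. In Theorem~A we say nothing about possible non congruence subgroups, and for actions which are only continuous we do not prove that the image is finite.

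No Higgs bundle is attached to an action by homeomorphisms. In Section~\ref{curv} we use instead Garnett's harmonic measures~\cite{Ga} and the connection that Thurston derived from them. This is the approach of Frankel and Thurston to Wood's inequality on surfaces, for which we refer to Adachi, Matsuda and Nozawa~\cite{AMN}. Section~\ref{arith} bounds the divisibility of the canonical class of Kottwitz's varieties by reduction modulo $p$. The theorems are proved in Section~\ref{proof}. In Subsection~\ref{inequality} we show, using a dimension free gradient estimate, that the eigenvalues of the curvature of Thurston's connection decay almost quadratically. Subsection~\ref{vanishing} deals with actions whose Euler class vanishes, by a Bochner type argument in the spirit of Siu~\cite{Si}.

\section{The Euler class as the curvature of a circle bundle}\label{curv}

In this section $X$ is any closed connected Riemannian manifold, $\wt X$ is its universal cover, $\G=\pi_1(X)$, and $\rho:\G\to\Homeo$ is a representation. If $\rho$ has a finite orbit, the circle bundle has a section over a finite cover of $X$, so $\eu(\rho)=0$. If not, $\rho$ is semi-conjugate to a minimal action with the same Euler class, see~\cite{Gh2}. \emph{We assume in this section that $\rho$ is minimal.}

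\begin{lemma}
There is a family $(\mu_x)_{x\in\wt X}$ of probability measures on $S^1$ such that $\mu_{\gamma x}=\rho(\gamma)_\star\mu_x$ and such that $x\mapsto\mu_x(I)$ is harmonic for every Borel set $I$. These measures have full support and no atom.
\end{lemma}

\begin{proof}
A partition of unity gives a continuous equivariant family $\nu_x$ of probability measures. Let $p_s$ be the heat kernel of $\wt X$ and set $\nu^T_x=\frac1T\int_1^{T+1}\!\int p_s(x,y)\,\nu_y\,dy\,ds$. For $f$ continuous on $S^1$, the functions $x\mapsto\nu^T_x(f)$ are uniformly bounded and their Laplacians are $O(1/T)$. A subsequence of $\nu^T$ therefore converges to an equivariant family $\mu$ for which all the $\mu_x(f)$ are harmonic. The same then holds for bounded Borel functions $f$.

By Harnack's inequality the $\mu_x$ are mutually equivalent. Their common support is invariant, hence is $S^1$. The function $(x,\xi)\mapsto\mu_x(\{\xi\})$ is upper semicontinuous and $\G$-invariant, so it has a maximum $c$. By the maximum principle, the set of $\xi$ with $\mu_x(\{\xi\})=c$ does not depend on $x$. If $c>0$, this is a nonempty finite invariant set, which is impossible.
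\end{proof}

Fix $o\in\wt X$ and identify $S^1$ with $\R/\Z$ in such a way that $\mu_o$ is the Lebesgue measure $dt$. Set $\theta(x,t)=\mu_x([0,t])$ for $0\leq t\leq 1$, and extend $\theta$ by $\theta(x,t+1)=\theta(x,t)+1$. The difference quotients of $\theta$ in $t$ are positive harmonic functions of $x$, equal to $1$ at $o$. For almost every $t$ they converge on a countable dense set, hence in $C^\infty_{\rm loc}$ by Harnack's inequality. Therefore
$$
\theta(x,t)=\int_0^t h(x,s)\,ds,
$$
where the functions $h(\cdot,s)$ are positive and harmonic, and where $\log h$ and all its derivatives in $x$ are locally bounded, uniformly in $s$. In particular $(x,t)\mapsto(x,\theta)$ is a locally bi-Lipschitz change of coordinates.

In the new coordinates, $\gamma\in\G$ acts on $\wt X\times S^1$ by $(x,\theta)\mapsto(\gamma x,\theta+c_\gamma(x))$, where $c_\gamma(x)=\theta(\gamma x,\rho(\gamma)0)$ is smooth. Thus $P=\G\backslash(\wt X\times S^1)$ is a smooth principal $\R/\Z$-bundle over $X$. We call \emph{leaves} the images of the sets $\{t=\text{const}\}$. A \emph{horizontal form} $\phi$ is a form on $\wt X$ depending on the parameter $\theta$, or equivalently on $t$. We write
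$$
\phi'=\partial_\theta\phi,\qquad \la\phi\ra=\int_0^1\phi\,d\theta=\int_0^1\phi\,h\,dt,
$$
and we denote by $D$ the exterior derivative in $x$ at fixed $t$.

\begin{propdef}\label{omega}
Let $a=\la D\theta\ra$ and $\beta=D\theta-a$. Then $\beta$ is a Lipschitz horizontal $1$-form on $P$, with $\la\beta\ra=0$ and $\beta'=D\log h$. The form $d\theta-a$ is a smooth connection on $P$, whose curvature is the \emph{Euler form}
$$
\Omega=-da=\la\beta\wedge\beta'\ra .
$$
In particular $[\Omega]=\pm\eu(\rho)$, the sign being a matter of convention.
\end{propdef}

\begin{proof}
The form $a=\int_0^1 h\,D\theta\,dt$ is smooth, and $D\theta$ is locally Lipschitz with $(D\theta)'=Dh/h$. The action of $\gamma$ adds $dc_\gamma$ to each of $d\theta$, $D\theta$ and $a$, so $\beta$ and $d\theta-a$ descend to $P$. Finally
$$
-da=\int_0^1 D\theta\wedge Dh\,dt=\la D\theta\wedge\beta'\ra=\la\beta\wedge\beta'\ra.\qedhere
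$$
\end{proof}

Let $\nabla=d_x+a\wedge\partial_\theta$ be the covariant exterior derivative of this connection, $d_x$ being taken at fixed $\theta$. We have
\begin{equation}\label{rules}
D\phi=\nabla\phi+\beta\wedge\phi',\qquad d\la\phi\ra=\la\nabla\phi\ra,\qquad\nabla^2\phi=-\Omega\wedge\phi'.
\end{equation}
The first two formulas hold almost everywhere for Lipschitz horizontal forms, and the third holds for smooth ones. Differentiating $\int\phi\,h\,dt$ gives moreover
\begin{equation}\label{stokes}
d\la\phi\ra=\la D\phi+\beta'\wedge\phi\ra .
\end{equation}
This formula needs no transverse regularity. It holds for every bounded measurable $\phi$ which is uniformly Lipschitz along the leaves.

\section{The canonical class: Kottwitz lattices}\label{arith}

Let $E$ be an imaginary quadratic field and $n=m+1\geq5$ a prime. Let $\mathcal D$ be a division algebra of dimension $n^2$ over its center $E$, with an involution $\dagger$ of the second kind. Let $\mathbf G$ be the $\Q$-group of elements $g$ of $\mathcal D^\times$ such that $gg^\dagger$ is a scalar. We assume that its derived group $\mathbf G_1=\SU(\mathcal D,\dagger)$ satisfies $\mathbf G_1(\R)\simeq\SU(m,1)$. A \emph{Kottwitz lattice} is a congruence subgroup of $\mathbf G_1(\Q)$.

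For a neat compact open subgroup $U$ of $\mathbf G(\mathbb A_f)$, the Shimura variety
$$
S_U=\mathbf G(\Q)\backslash\big(\Bm\times\mathbf G(\mathbb A_f)/U\big)
$$
is a disjoint union of compact quotients of the ball $\Bm$ by the groups $\G_g=\mathbf G(\Q)\cap gUg^{-1}$. These groups lie in $\mathbf G_1(\Q)$, because the units of $E$ are roots of unity.

\begin{thm}[Clozel~\cite{Cl}]
Every connected component of $S_U$ has the same Betti numbers as $\mathbb P^m(\C)$ in degrees less than $m$. In particular its second Betti number is $1$.
\end{thm}

If $X$ is a projective manifold with $K_X$ ample and $b_2(X)=1$, we call \emph{index} of $X$ the positive integer $\iota(X)$ such that $c_1(K_X)/\iota(X)$ generates $H^2(X,\Z)/\text{torsion}$. The aim of this section is the following proposition.

\begin{prop}\label{index}
Every Kottwitz lattice $\G$ has a torsion free subgroup $\G'$ of finite index such that $X=\G'\backslash\Bm$ satisfies $b_2(X)=1$ and $\iota(X)\leq24(m+1)$.
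\end{prop}

We shall exhibit curves, in characteristic $p$, whose degree does not depend on the level. We first quote what we need.

Let $p$ be a prime which is inert in $E$ and large enough with respect to $(\mathcal D,\dagger,U)$, and fix an isomorphism $\C\simeq\overline\Q_p$. By Kottwitz~\cite{Ko}, $S_U$ has a smooth projective model $\mathcal S$ over $\mathcal O_{E_p}$, which is a moduli space of polarized abelian varieties with endomorphisms. By Morita equivalence, the universal abelian scheme gives a $p$-divisible group of dimension $n$ with an action of $\mathcal O_{E_p}$ of signature $(1,n-1)$. Its Lie algebra splits as ${\rm Lie}_0\oplus{\rm Lie}_1$, where ${\rm Lie}_0$ is a line bundle. On each complex component $X$, ${\rm Lie}_0$ is up to duality the Hodge line bundle of the standard local system of rank $n$. Hence
\begin{equation}\label{hodge}
c_1(K_X)=\pm\, n\,c_1({\rm Lie}_0)\quad\text{in }H^2(X,\R).
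\end{equation}
In particular $\iota(X)=n\,d(X)$ for some integer $d(X)$.

Let $\mathbb F=\overline{\mathbb F}_p$ and let $W$ be its ring of Witt vectors. The supersingular locus of $\mathcal S_{\mathbb F}$ is nonempty~\cite{ViW}, and it is uniformized as follows.

\begin{thm}[Rapoport-Zink~\cite{RZ}, Vollaard~\cite{Vo}, Vollaard-Wedhorn~\cite{VW}]
Let $\mathcal N$ be the reduced moduli space of principally polarized $p$-divisible groups of signature $(1,n-1)$ with a quasi-isogeny of height zero to a fixed supersingular one. There is a morphism $\mathcal N\to\mathcal S_{\mathbb F}$ compatible with the universal $p$-divisible groups.

Let $(N_0\oplus N_1,\mathsf F,\mathsf V)$ be the fixed covariant isocrystal and $(\cdot,\cdot)$ its polarization. For $x,y\in N_0$ and for a $W$-lattice $A\subset N_0$, set $\{x,y\}=(x,\mathsf Fy)$ and $A^*=\{y\in N_0:\{A,y\}\subset W\}$.

{\rm (i)} The points of $\mathcal N(\mathbb F)$ are the lattices $A$ such that $pA^*\subset A\subset A^*$ and $A/pA^*$ has length one. The corresponding Dieudonn\'e module $M_0\oplus M_1$ is given by $M_0=A$ and $\mathsf VM_1=pA^*$.

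{\rm (ii)} There is a lattice $\Lambda$ (a vertex lattice of type $3$), invariant under $\mathsf V^{-1}\mathsf F$, with $p\Lambda^*\subset\Lambda\subset\Lambda^*$ and $\Lambda/p\Lambda^*\simeq\mathbb F^3$. In suitable coordinates, the form induced by $\{\cdot,\cdot\}$ on this quotient is a nonzero multiple of $\sum x_iy_i^p$.
\end{thm}

\begin{lemma}\label{curve}
There is a morphism from a smooth connected projective curve to $\mathcal S_{\mathbb F}$ along which ${\rm Lie}_0$ has degree $-p^r(p^2-1)$, for some $r\geq 0$.
\end{lemma}

\begin{proof}
As in~\cite{Vo,VW}, consider the Fermat curve $C=\{\sum y_i^{p+1}=0\}$ in $\mathbb P^2_{\mathbb F}$. A point $[y]$ of $C$ gives a line $\ell=\mathbb Fy$ contained in the plane $\Pi=\{x:\sum x_iy_i^p=0\}$. If $A$ is the preimage of $\Pi$ in $\Lambda$, then $pA^*$ is the preimage of $\ell$. So $A$ is a point of $\mathcal N$, and at this point
$$
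{\rm Lie}_0=M_0/\mathsf VM_1=\Pi/\ell .
$$
Over a perfect ring, $p$-divisible groups are classified by their Dieudonn\'e modules exactly as over a perfect field (Gabber, Lau~\cite{La}). The same formulas therefore define a morphism from the perfection of $C$ to $\mathcal N$, under which ${\rm Lie}_0$ pulls back to $\Pi/\ell$.

Since $\mathcal S_{\mathbb F}$ is of finite type, the resulting morphism to $\mathcal S_{\mathbb F}$ and this identification of bundles are defined on a finite purely inseparable cover of $C$, say of degree $p^r$. Now $\ell=\mathcal O_C(-1)$ and $\det\Pi=\mathcal O_C(-p)$. Hence $\Pi/\ell=\mathcal O_C(1-p)$, which has degree $(1-p)(p+1)$ on $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{index}]
Fix a compact open subgroup $U_0$ and representatives $g_1,\dots,g_s$ of $\mathbf G(\Q)\backslash\mathbf G(\mathbb A_f)/U_0$. If $U$ is neat and normal in $U_0$, every component of $S_U$ is isomorphic to some $\G_{g_i}\backslash\Bm$. We take $U$ so small that all the $\G_{g_i}$ are contained in $\G$. By Clozel's theorem, it is enough to find one component $X$ such that $d(X)$ divides $24$.

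Let $N$ be a common multiple of $16$, of the discriminant of $E$, and of the $d(X)$ for all components $X$. Choose an integer $b$ which is congruent to $2$ modulo the odd part of $N$, and to $3$ modulo $16$. Then $b$ is prime to $N$, and $\gcd(b^2-1,N)$ divides $24$. The quadratic character of $E$ is odd, so it takes the value $-1$ at $b$ or at $-b$. By Dirichlet's theorem there are thus arbitrarily large inert primes $p\equiv\pm b \pmod N$. We fix one.

The curve of Lemma~\ref{curve} maps to the reduction of some component $X$. Let $L$ be a line bundle on $X$ whose class generates $H^2(X,\Z)/\text{torsion}$. After a finite extension of $E_p$, the closure of $X$ is a smooth connected component of the model, and $L$ extends to it. By~\eqref{hodge}, $L^{d(X)}\otimes{\rm Lie}_0^{\pm1}$ is numerically trivial on the generic fiber for one choice of sign, hence also on the special fiber. So $d(X)$ divides $p^r(p^2-1)$. It also divides $N$, which is prime to $p$. Therefore it divides $24$.
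\end{proof}

\section{Proof of the main results}\label{proof}

Theorem~A is a consequence of Proposition~\ref{index} and of the following statement, in which the ball plays no role.

\begin{theo}\label{criterion}
Let $X$ be a projective manifold of dimension $m\geq2$ with $K_X$ ample, $b_2(X)=1$ and
$$
\iota(X)\leq\frac{m^2}{74\log(6m)}.
$$
Then every representation $\rho:\pi_1(X)\to\Homeo$ has a finite orbit. If its image consists of $C^1$ diffeomorphisms, it is finite.
\end{theo}

Indeed, $24\cdot74\,(m+1)\log(6m)\leq m^2$ for $m\geq25000$, and both conclusions pass from a finite index subgroup to the whole group. We begin with Theorem~B, then we study actions with vanishing Euler class.

\subsection{Proof of the Milnor-Wood type inequalities}\label{inequality}

Every $2$-form $\phi$ on a Euclidean space can be written $\sum_j\lambda_j\,e_{2j-1}\wedge e_{2j}$, with $(e_i)$ orthonormal and $\lambda_1\geq\lambda_2\geq\dots\geq0$. We call the $\lambda_j=\lambda_j(\phi)$ the eigenvalues of $\phi$. Each of them, counted twice, is a singular value of the associated skew-symmetric matrix. Hence $\|\phi\|=\sum_j\lambda_j(\phi)$ is a norm. Moreover, by Weyl's inequalities, if $\phi_0$ is a sum of $N-1$ decomposable forms then
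\begin{equation}\label{weyl}
\sum_{j\geq N}\lambda_j(\phi)\leq\|\phi-\phi_0\| .
\end{equation}

The core of Theorem~B is a Riemannian estimate which does not involve the dimension.

\begin{prop}\label{decay}
Let $X$ be a closed Riemannian manifold with ${\rm Ric}\geq-1$, and let $\rho:\pi_1(X)\to\Homeo$ be minimal. At every point of $X$, the eigenvalues $\nu_1\geq\nu_2\geq\cdots$ of $2\pi\Omega$ satisfy
$$
\sum_{j\geq1}\nu_j\leq4\qquad\text{and}\qquad\sum_{j\geq N}\nu_j\leq\frac{5\log(6N)}{N}\quad\text{for all }N\geq1 .
$$
\end{prop}

We need a gradient estimate, which is the stationary form of estimates of Hamilton~\cite{Ha} and Bakry-Ledoux~\cite{BL}. We include its short proof.

\begin{lemma}\label{gradient}
Let $X$ be as above and let $g$ be a smooth positive function on $(0,1)$ with $gg''\leq-1$. Then every harmonic function $u:\wt X\to(0,1)$ satisfies $|du|\leq g(u)$.
\end{lemma}

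\begin{proof}
Replacing $u$ by $\delta+(1-2\delta)u$ and letting $\delta\to0$, we may restrict to harmonic functions with values in $[\delta,1-\delta]$. They form a $\G$-invariant set which is compact in $C^\infty_{\rm loc}$. So $Q=|du|^2/g(u)^2$ attains its maximum over all such $u$ and all points of $\wt X$.

Let $w=\int_{1/2}^uds/g(s)$. Then $Q=|dw|^2$ and $\Delta w=-g'(u)\,Q$. Bochner's formula gives
$$
\tfrac12\Delta Q\geq -(gg'')(u)\,Q^2-g'(u)\,dw\cdot dQ-Q .
$$
At the maximum this yields $0\geq Q^2-Q$, so $Q\leq1$.
\end{proof}

We shall use the two functions defined by
$$
g_1(s)^2=\frac{4}{\sqrt3\,\pi^2}(\sin\pi s)^{3/2},\qquad g_2(s)^2=2s^2\log\frac1s .
$$
Both are admissible. With $y=\sin^2\pi s$, we have $g_1g_1''=-\sqrt3\,y^{-1/4}(1+3y)/4$. This is at most $-1$, by the arithmetic-geometric inequality applied to $\frac13,\frac13,\frac13,3y$. Also $g_2g_2''=-1-1/(2\log\frac1s)$.

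\begin{proof}[Proof of Proposition~\ref{decay}]
Fix $x\in\wt X$ and regard $\beta$ as a Lipschitz loop in $T^\star_x\wt X$. Given $\theta_0\in\R$ and $s\in(0,1)$, choose $t_0,t_1$ with $\theta(x,t_0)=\theta_0$ and $\theta(x,t_1)=\theta_0+s$. The harmonic function $u=\theta(\cdot,t_1)-\theta(\cdot,t_0)$ takes its values in $(0,1)$. At $x$, its value is $s$ and its differential is $\beta(\theta_0+s)-\beta(\theta_0)$. By Lemma~\ref{gradient},
$$
|\beta(\theta_0+s)-\beta(\theta_0)|\leq g_i(s),\qquad i=1,2 .
$$
Write $\beta=\sum_{l\geq1}(p_l\cos2\pi l\theta+q_l\sin2\pi l\theta)$ and set $\varepsilon_l=\frac12(|p_l|^2+|q_l|^2)$. By Parseval's formula,
\begin{equation}\label{parseval}
4\sum_{l\geq1}\varepsilon_l\sin^2(\pi ls)\leq g_i(s)^2 .
\end{equation}
On the other hand $\Omega=\la\beta\wedge\beta'\ra=2\pi\sum_l l\,p_l\wedge q_l$, and $\|p_l\wedge q_l\|\leq\varepsilon_l$. The important point is that each frequency contributes a single decomposable form. Thus~\eqref{weyl} gives
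\begin{equation}\label{tail}
\sum_{j\geq N}\nu_j\leq4\pi^2\sum_{l\geq N}l\,\varepsilon_l .
\end{equation}

Take $i=1$ in~\eqref{parseval}, divide by $\sin^2\pi s$ and integrate over $(0,1)$. Since $\int_0^1\sin^2(\pi ls)/\sin^2(\pi s)\,ds=l$, we get
$$
\sum_j\nu_j\leq\frac4{\sqrt3}\int_0^1\frac{ds}{\sqrt{\sin\pi s}}=\frac{4\,\Gamma(1/4)}{\sqrt{3\pi}\ \Gamma(3/4)}=3.85\ldots<4 .
$$
Now take $i=2$, divide by $s^2$ and integrate over $(0,\frac1{2N})$. For $l\geq N$ this interval contains $(0,\frac1{2l})$, on which $\sin(\pi ls)\geq2ls$. Therefore
$$
8\sum_{l\geq N}l\,\varepsilon_l\leq2\int_0^{1/2N}\log\frac1s\,ds=\frac{\log(2eN)}{N}.
$$
We conclude by~\eqref{tail}, since $\pi^2/2<5$ and $2e<6$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $\rho$ has a finite orbit there is nothing to prove, so we may assume that it is minimal. Let $\eta$ be a K\"ahler form and $\delta>0$. As $K_X$ is nef, the theorem of Aubin and Yau~\cite{Ya} provides a K\"ahler form $\omega$ in the class $2\pi c_1(K_X)+\delta[\eta]$ such that ${\rm Ric}\,\omega=-\omega+\delta\eta$. Proposition~\ref{decay} applies to this metric.

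Let $\sigma_k$ be the $k$-th elementary symmetric function. Writing $2\pi\Omega$ in normal form and using Wirtinger's inequality, we get
$$
|(2\pi\Omega)^k\wedge\omega^{m-k}|\leq\binom mk^{-1}\sigma_k(\nu_1,\dots,\nu_m)\ \omega^m .
$$
For $k=1$, the coefficient of $\omega^m$ is at most $4/m$.

In general, put $w_j=\sum_{N=1}^{\min(j,k)}2N$. The product of the $w_j$ over any $k$ distinct indices is at least $k!\,(k+1)!$, and
$$
\sum_jw_j\nu_j=\sum_{N=1}^k2N\sum_{j\geq N}\nu_j\leq10\,k\log(6k).
$$
By Maclaurin's inequality,
$$
\frac{\sigma_k(\nu_1,\dots,\nu_m)}{\binom mk}\leq\frac{\sigma_k(w_1\nu_1,\dots,w_m\nu_m)}{\binom mk\,k!\,(k+1)!}\leq\frac1{k!\,(k+1)!}\left(\frac{10\,k\log(6k)}m\right)^k .
$$
It remains to integrate over $X$ and to let $\delta\to0$.
\end{proof}

\subsection{Actions with vanishing Euler class}\label{vanishing}

Here $(X,\omega)$ is any compact K\"ahler manifold of dimension $m\geq2$. We compare Stokes' formula along the leaves with Stokes' formula for the connection. The computation is modeled on Siu's $\partial\bar\partial$-Bochner formula~\cite{Si} and on the integral formulas for foliations of~\cite{BLR}. The idea of looking for pluriharmonic measures for actions of K\"ahler groups goes back to Frankel.

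\begin{prop}\label{rankone}
Let $\rho:\pi_1(X)\to\Homeo$ be minimal, and assume that $\eu(\rho)^2\cdot[\omega]^{m-2}=0$. Then either $\rho$ is conjugate to an action by rotations, or $X$ carries a nonzero closed semipositive $(1,1)$-form $\Phi$ such that $\Phi\wedge\Phi=0$.
\end{prop}

\begin{proof}
Let $J$ act on forms as the algebra automorphism such that $J\,dx=dy$ for every local holomorphic function $x+iy$. For a real $2$-form $\phi$, let $\phi^\pm=\frac12(\phi\pm J\phi)$, so that $\phi^+$ is its part of type $(1,1)$. For horizontal $2$-forms on $P$, set
$$
[\phi_1,\phi_2]=\int_X\la\phi_1\wedge\phi_2\ra\wedge\omega^{m-2}.
$$
The two eigenspaces of $J$ are orthogonal for this pairing. It is positive definite on forms with $\phi=\phi^-$, and negative definite on primitive $(1,1)$-forms.

\smallskip
\emph{The function $h$ is pluriharmonic in $x$.} Put
$$
\alpha=J\beta,\qquad B=\beta\wedge\alpha',\qquad G=\la B\ra .
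$$
Then $JB=\beta'\wedge\alpha$, so that
\begin{equation}\label{Bplus}
B^+=\tfrac12(\beta\wedge\alpha)'\qquad\text{and}\qquad G=G^-=\la B^-\ra .
\end{equation}
Since $\la\alpha\ra=0$, formulas~\eqref{rules} give $\la D\alpha\ra=G$. On the other hand $D\alpha=DJD\theta-dJa$, and the last term does not depend on $\theta$. Hence
$$
D\alpha=S+G,\qquad\text{where }S=DJD\theta-\la DJD\theta\ra .
$$
As $\theta(\cdot,t)$ is harmonic, $S$ is a primitive $(1,1)$-form.

Apply~\eqref{stokes} to $\alpha\wedge D\alpha\wedge\omega^{m-2}$ and integrate over $X$. We obtain $[D\alpha,D\alpha]+[JB,D\alpha]=0$. Here $[D\alpha,D\alpha]=[S,S]+[G,G]$ and $[JB,D\alpha]=[B^+,S]-[G,G]$. Therefore
\begin{equation}\label{first}
[B^+,S]=-[S,S].
\end{equation}

For a smooth horizontal $1$-form $\phi$, formulas~\eqref{rules} and an integration by parts give $[\nabla\phi,\nabla\phi]=-[\Omega,\phi\wedge\phi']$. Both sides are continuous for the $W^{1,2}$ norm on $P$, so this also holds for the Lipschitz form $\alpha$. Since $\la\alpha\wedge\alpha'\ra=J\Omega$,
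$$
[\nabla\alpha,\nabla\alpha]=-[\Omega,J\Omega]=2[\Omega^-,\Omega^-]-[\Omega,\Omega].
$$
But $\nabla\alpha=S+G-B$ and $B\wedge B=0$. So by~\eqref{first} the left hand side equals
$$
[S,S]+[G,G]-2[B^+,S]-2[G,G]=3[S,S]-[G,G].
$$
Altogether,
$$
\eu(\rho)^2\cdot[\omega]^{m-2}=[\Omega,\Omega]=-3[S,S]+[G,G]+2[\Omega^-,\Omega^-].
$$
The three terms on the right are nonnegative, so they vanish. Thus $S=G=0$ and $D\alpha=0$. Moreover $DJD\theta$ is independent of $t$, and it vanishes for $t=0$. So $\theta$ and $h$ are pluriharmonic in $x$.

\smallskip
\emph{Construction of $\Phi$.} Let $T=\beta'\wedge\alpha'$, a semipositive horizontal $(1,1)$-form. As $h$ is pluriharmonic, $hT=h^{-1}Dh\wedge JDh$ is $D$-closed, that is
\begin{equation}\label{closed}
DT+\beta'\wedge T=0 .
\end{equation}
By~\eqref{stokes}, $\Phi=\la T\ra$ is a smooth closed semipositive $(1,1)$-form on $X$. If $\Phi=0$, then $Dh=0$, so $\mu_x=\mu_o$ for all $x$. The Lebesgue measure is then invariant and $\rho$ acts by rotations.

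It remains to show that $\Phi$ has rank at most one. Let $\Psi=\la\beta\wedge\alpha\ra$, and let
$$
\psi(\theta)=\int_0^1(s-\tfrac12)\,\alpha(\theta+s)\,ds
$$
be the Lipschitz horizontal form such that $\psi'=\alpha$ and $\la\psi\ra=0$. The operator $\nabla$ commutes with rotations, so $\nabla\psi$ is the primitive in $\theta$, with mean zero, of $\nabla\alpha=-B$. By~\eqref{Bplus}, $(\nabla\psi)^+=\frac12(\Psi-\beta\wedge\alpha)$. Hence
$$
(D\psi)^+=(\nabla\psi)^++\beta\wedge\alpha=\tfrac12(\Psi+\beta\wedge\alpha).
$$
Applying~\eqref{stokes} to $\psi\wedge T\wedge\omega^{m-2}$ and using~\eqref{closed}, we get $[D\psi,T]=0$, that is
$$
[\Psi,\Phi]+[\beta\wedge\alpha,T]=0 .
$$
All four forms are semipositive, so $\Psi\wedge\Phi\wedge\omega^{m-2}=0$ everywhere.

For a tangent vector $v$, the function $\theta\mapsto\beta(v)$ is Lipschitz with mean zero. It thus vanishes identically if and only if its derivative vanishes almost everywhere. It follows that $\Psi$ and $\Phi$ have the same kernel at each point. Where their rank is at least two, $\Psi\wedge\Phi\wedge\omega^{m-2}$ is positive. So the rank is everywhere at most one.
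\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Since $b_2(X)=1$, the class of a nonzero closed semipositive $(1,1)$-form is a positive multiple of a K\"ahler class. Such a form cannot have square zero.

This implies that $b_1(X')=0$ for every finite abelian cover $X'$ of $X$, including $X$ itself. Otherwise there would be a nonzero holomorphic $1$-form $\zeta$ on $X'$ on which the Galois group acts by a character, and $i\zeta\wedge\bar\zeta$ would descend to $X$.

Assume that $\rho$ has no finite orbit. After a semi-conjugacy we may suppose it minimal. Since the Euler class is integral, $\eu(\rho)=\frac{q}{\iota(X)}\,c_1(K_X)$ for some $q\in\Z$. Theorem~B with $k=m$, together with $m!\geq(m/e)^m$, gives
$$
\frac{|q|}{\iota(X)}\leq\frac{10\log(6m)}{(m!)^{2/m}}\leq\frac{10\,e^2\log(6m)}{m^2}<\frac{74\log(6m)}{m^2}\leq\frac1{\iota(X)} .
$$
Hence $q=0$ and Proposition~\ref{rankone} applies. Its second alternative has been excluded, so $\rho$ is conjugate to an action by rotations. As $b_1(X)=0$, its image is finite, which contradicts minimality. Therefore $\rho$ has a finite orbit.

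The group $\pi_1(X)$ permutes this orbit cyclically. The subgroup $\G_0$ fixing it pointwise thus corresponds to a finite abelian cover, and ${\rm Hom}(\G_0,\R)=0$. By Thurston's stability theorem~\cite{Th}, a nontrivial finitely generated group of orientation preserving $C^1$ diffeomorphisms of a compact interval has a nontrivial homomorphism to $\R$. So if the action is of class $C^1$, $\G_0$ acts trivially and the image of $\rho$ is finite.
\end{proof}

\begin{thebibliography}{AMN}

\bibitem[AMN]{AMN} M. Adachi, Y. Matsuda, H. Nozawa, \emph{Harmonic measures and rigidity for surface group actions on the circle}, arXiv:2207.08411.

\bibitem[BL]{BL} D. Bakry, M. Ledoux, \emph{L\'evy-Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. 123 (1996).

\bibitem[BLR]{BLR} F. Brito, R. Langevin, H. Rosenberg, \emph{Int\'egrales de courbure sur des vari\'et\'es feuillet\'ees}, J. Differential Geom. 16 (1981).

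\bibitem[BM]{BM} M. Burger, N. Monod, \emph{Bounded cohomology of lattices in higher rank Lie groups}, J. Eur. Math. Soc. 1 (1999).

\bibitem[Cl]{Cl} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. 72 (1993).

\bibitem[CG]{CG} M. Costantini, D. Greb, \emph{Milnor-Wood inequality for klt varieties of general type and uniformization}, arXiv:2308.05586.

\bibitem[DH]{DH} B. Deroin, S. Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem[Ga]{Ga} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. 51 (1983).

\bibitem[Gh1]{Gh1} \'E. Ghys, \emph{Actions de r\'eseaux sur le cercle}, Invent. Math. 137 (1999).

\bibitem[Gh2]{Gh2} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. 47 (2001).

\bibitem[Gr]{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

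\bibitem[Ha]{Ha} R. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993).

\bibitem[Kl]{Kl} B. Klingler, \emph{Symmetric differentials, K\"ahler groups and ball quotients}, Invent. Math. 192 (2013).

\bibitem[Ko]{Ko} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[KM1]{KM1} V. Koziarz, J. Maubon, \emph{The Toledo invariant on smooth varieties of general type}, J. Reine Angew. Math. 649 (2010); arXiv:0810.4805.

\bibitem[KM2]{KM2} V. Koziarz, J. Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. 185 (2017).

\bibitem[La]{La} E. Lau, \emph{Smoothness of the truncated display functor}, J. Amer. Math. Soc. 26 (2013).

\bibitem[Na]{Na} A. Navas, \emph{Actions de groupes de Kazhdan sur le cercle}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.

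\bibitem[Si]{Si} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem[Th]{Th} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974).

\bibitem[ViW]{ViW} E. Viehmann, T. Wedhorn, \emph{Ekedahl-Oort and Newton strata for Shimura varieties of PEL type}, Math. Ann. 356 (2013).

\bibitem[Vo]{Vo} I. Vollaard, \emph{The supersingular locus of the Shimura variety for ${\rm GU}(1,s)$}, Canad. J. Math. 62 (2010).

\bibitem[VW]{VW} I. Vollaard, T. Wedhorn, \emph{The supersingular locus of the Shimura variety of ${\rm GU}(1,n-1)$ II}, Invent. Math. 184 (2011).

\bibitem[Wo]{Wo} J. Wood, \emph{Bundles with totally disconnected structure group}, Comment. Math. Helv. 46 (1971).

\bibitem[Ya]{Ya} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

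\end{thebibliography}

\end{document}
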